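\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{\bf Equidistribution of closed positive currents\\ at the breaks of the dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a surjective holomorphic endomorphism of a compact K\"ahler manifold, or a dominant rational map defined over a number field. Suppose that its dynamical degrees satisfy $d_p>d_{p-1}$ and $d_p^2>d_{p-1}d_{p+1}$. We show that the normalized pull-backs of every closed positive $(p,p)$-current, taken along the orbits avoiding critical and indeterminacy points, converge to a multiple of the Green current. For holomorphic $f$, we characterize the currents whose full pull-backs have this property.
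\end{abstract}

\noindent\textbf{\textit{Keywords:}} Green currents, equidistribution, dynamical degrees, non-pluripolar product.

\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32U40, 32H50, 37F80, 37P30.

\section{Introduction}

Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $k$, and $f$ is a dominant meromorphic self-map of $X$. We ask when the normalized pull-backs of a closed positive current under the iterates of $f$ converge to a canonical limit. Their growth is governed by the numbers
$$\delta_s(n):=\int_X (f^n)^*\omega^s\wedge\omega^{k-s},\qquad d_s:=\lim_{n\to\infty}\delta_s(n)^{1/n}.$$
The dynamical degrees $d_s$ form a log-concave sequence with $d_0=1$. We put $d_{k+1}:=0$, and we call an integer $1\le p\le k$ a \emph{break} if
\begin{equation}\label{break}
d_p>d_{p-1}\qquad\text{and}\qquad d_p^2>d_{p-1}d_{p+1}.
\end{equation}
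As soon as $d_1>1$, the first index at which $d_s$ is maximal is a break. There may be several others.

Ahn and Vu \cite{AV} considered a holomorphic map with simple action on cohomology and the index $p$ of its main dynamical degree. They proved that if $S=\langle R_1\wedge\dots\wedge R_p\rangle$ is a non-pluripolar product, then $d_p^{-n}(f^n)^*S$ converges to a multiple of the Green current. We extend this to all breaks, with no simplicity assumption, to arbitrary currents, and to rational maps.

Let $\Sigma$ be the proper analytic set of points at which $f$ is not a local biholomorphism. Let $U_n$ be the set of $x$ such that $x,f(x),\dots,f^{n-1}(x)\notin\Sigma$. For a closed positive current $S$, we denote by $(f^n)^\bullet S$ the pull-back of $S$ to $U_n$, extended by zero to $X$. If $S$ gives no mass to proper analytic sets, this is the usual strict transform, and it equals $(f^n)^*S$ when $f$ is holomorphic. Our main result is the following.

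\begin{theorem}\label{main}
Assume that $f$ is holomorphic, or that $X$ is projective and $X,f$ are defined over $\Qb$. Let $p$ be a break. Then $d_p^{-n}(f^n)^*\omega^p$ converges to a non-zero closed positive current $T^+$ which gives no mass to pluripolar sets. For \emph{every} closed positive $(p,p)$-current $S$ on $X$,
$$d_p^{-n}(f^n)^\bullet S\to c\,T^+,\qquad c=\lim_{n\to\infty}\frac{\|(f^n)^\bullet S\|}{\delta_p(n)}.$$
\end{theorem}

Non-pluripolar products give no mass to proper analytic sets, so this contains the theorem of \cite{AV}, with the same constant. For a holomorphic map, the full pull-back $(f^n)^*S$ is defined for all $S$, and we obtain a necessary and sufficient condition.

\begin{theorem}\label{holo}
Let $f$ be holomorphic and let $p$ be a break. For a closed positive $(p,p)$-current $S$, the limit $c(S):=\lim\|(f^n)^*S\|/\delta_p(n)$ exists and depends only on the class of $S$. There is a proper analytic set $\cE$, possibly empty, with $f^{-1}(\cE)=\cE$, such that
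$$d_p^{-n}(f^n)^*S\to c(S)\,T^+\quad\text{if and only if}\quad c(\one_{\cE}S)=0 .$$
In particular, the convergence holds whenever $S$ has no mass on $\cE$.
\end{theorem}

Neither inequality in \eqref{break} can be dropped, even for non-pluripolar products. For the first, take the identity and $p=k$. For the second, take $f=[z_0^2:\dots:z_k^2]$ on $\PP^k$, $p<k$, and $S=(dd^c\log\|(z_0,\dots,z_p)\|)^p$. The normalized pull-backs of $S$ are cones of mass one with vertex $[0:\dots:0:1]$. Their limits therefore have a positive Lelong number there, while the Green current has none.

Theorem \ref{main} as stated does not extend to all meromorphic maps either: Buff \cite{Bu} constructed birational maps of $\PP^2$ whose Green current is carried by a pluripolar set. The assumption on $f$ enters the proof of Theorem \ref{main} only through Proposition \ref{tight}.

We recall the closest earlier results. For automorphisms, see Dinh--Sibony \cite{DS3}. For $p=k$, see Dinh--Nguyen--Truong \cite{DNT}. Ahn \cite{Ah} treated holomorphic maps with $d_{p-1}<d_p$ and currents that are smooth near an invariant analytic set. Luo and Vergamini \cite{LV} treated all currents of the main bidegree, for holomorphic correspondences with simple action on cohomology and small local multiplicities. These two papers obtain an exponential speed, whereas we give no speed. Theorem \ref{holo} answers positively the question on generic analytic sets raised in \cite[Section 1]{Ah}. On $\PP^k$, where the only break of an endomorphism is $p=k$, the Dinh--Sibony conjecture for cycles was recently proved by Liu, Yang and You \cite{LYY}. Number fields were used to control Green currents of birational maps in \cite{JR,GV}.

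Our main tool is a reverse Khovanskii--Teissier inequality for forms that are almost closed. It shows that $(f^n)^*$ is close to an operator of rank one on such forms. We apply it to a regularization of $S$, cut off along the orbits that pass too close to $\Sigma$. This gives only a lower bound for the limit currents, but the lower bound is sharp enough to force convergence.

\section{Masses of wedge-products}

Positivity is meant in the weak sense unless stated otherwise. The mass of a positive $(s,s)$-current is $\|P\|=\int P\wedge\omega^{k-s}$. We take $dd^c=\frac i\pi\partial\bar\partial$ and write $M_u=M+dd^cu$. The letter $C$ denotes constants that may change from line to line.

A \emph{model} is a modification $Y\to X$ with $Y$ compact K\"ahler. Finitely many iterates of $f$ become holomorphic on a suitable model. Pull-backs and push-forwards of smooth forms by iterates are regarded as forms with $L^1$ coefficients, on $X$ or on a model. These operations commute with $dd^c$. Products of such forms are taken pointwise, and their integrals are computed on a model where all factors are smooth.

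For closed forms, the next lemma is the reverse Khovanskii--Teissier inequality (see \cite{LX}). The proof follows Popovici's use of Yau's theorem \cite{Po}.

\begin{lemma}\label{KT}
Let $(Y,\omega_Y)$ be a compact K\"ahler manifold of dimension $k$, and let $M$ be a smooth closed $(1,1)$-form with $0\le M\le\omega_Y$. Let $P$ be a positive $(s,s)$-form and $Q$ a strongly positive $(k-s,k-s)$-form, both with $L^1$ coefficients, such that $\nu=P\wedge Q$ has finite mass. Suppose that $dd^cP\ge-D_P$ and $dd^cQ\ge-D_Q$, where $D_P,D_Q$ are closed positive currents. For $m\ge1$, let $\nu[m]$ be the supremum of $\nu\{u\le-m\}$ over all smooth $\omega_Y$-psh functions $u$ with $\max u=0$. Then
\begin{multline*}
(\|\nu\|-2\nu[m])\int M^k\le\binom ks\Big(\int P\wedge M^{k-s}+2km\int D_P\wedge M^{k-s-1}\Big)\\
\times\Big(\int Q\wedge M^{s}+2km\int D_Q\wedge M^{s-1}\Big).
\end{multline*}
\end{lemma}

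\begin{proof}
By approximating $M$ with $(1-\eps)M+\eps\omega_Y$, we may assume that $M$ is K\"ahler. We may also assume $\nu\neq0$. Write $\nu=gM^k$. Choose a smooth $g'>0$ with the same integral as $g$ and with $\int|g-g'|M^k\le\eps$.

Yau's theorem \cite{Ya} gives a smooth $M$-psh function $u$ with $\max u=0$ and $M_u^k=cg'M^k$, where $c=\|\nu\|^{-1}\int M^k$. Let $v$ be a smooth $M$-psh function with $-2m\le v\le0$ and $v=u$ on $\{u>-m\}$. On this set, the densities with respect to $M^k$ satisfy
$$(P\wedge Q)\cdot M_v^k\le\binom ks(P\wedge M_v^{k-s})\cdot(Q\wedge M_v^s).$$
Indeed, this is linear in $Q$. For decomposable $Q$ it says that, in an $M_v$-orthonormal basis, one diagonal coefficient of $P$ is at most the sum of all of them.

Take square roots and integrate over $\{u>-m\}$. Since $\sqrt{gg'}\ge g-|g-g'|$, the Cauchy--Schwarz inequality gives
$$c\,\max(0,\|\nu\|-\nu[m]-\eps)^2\le\binom ks\int P\wedge M_v^{k-s}\int Q\wedge M_v^s .$$
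Moreover,
$$\int P\wedge(M_v^{k-s}-M^{k-s})=\sum_i\langle dd^cP,\,vM_v^i\wedge M^{k-s-1-i}\rangle\le2km\int D_P\wedge M^{k-s-1},$$
and likewise for $Q$. Let $\eps\to0$ and use $(\|\nu\|-\nu[m])^2\ge\|\nu\|(\|\nu\|-2\nu[m])$.
\end{proof}

The measure $\nu$ is absolutely continuous, so $\nu[m]\to0$ as $m\to\infty$. For closed $P$ and $Q$ we therefore have
\begin{equation}\label{closedKT}
\int P\wedge Q\int M^k\le\binom ks\int P\wedge M^{k-s}\int Q\wedge M^s .
\end{equation}
On $X$, this gives the inequality $\int P\wedge Q\le C\|P\|\|Q\|$ of \cite{DS1}. Applying it twice, we obtain
\begin{equation}\label{mixed}
\int(f^{a+b})^*P\wedge(f^a)^*\omega^i\wedge\omega^{k-s-i}\le C\|P\|\,\delta_s(b)\,\delta_{s+i}(a)
\end{equation}
for every closed positive $(s,s)$-form $P$ that is smooth on a model. In particular $\delta_s(a+b)\le C\delta_s(a)\delta_s(b)$, and hence $\delta_s(n)\ge C^{-1}d_s^n$.

From now on, $p$ is a break, $q:=k-p$ and $\lambda:=d_p$. We call $r$ \emph{admissible} if
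$$\max(1,d_{p+1}/d_p)<r<d_p/d_{p-1}.$$
For such an $r$, log-concavity gives a constant $\sigma<1$ with
\begin{equation}\label{gap}
\delta_s(n)\le C\lambda^nr^{(s-p)n}\sigma^n\qquad\text{for all }s\ne p .
\end{equation}
We take $\sigma$ close enough to $1$ that $r\sigma$ is also admissible.

The following asymptotic formula is due to Hu \cite{Hu}, after \cite{BFJ,DF} in codimension one. We include a short proof.

\begin{proposition}\label{degree}
There is $\kappa>0$ such that $\delta_p(n)=\lambda^n(\kappa+O(\sigma^n))$.
\end{proposition}

\begin{proof}
Put $\omega_n=r^{-n}(f^n)^*\omega$ and $\Delta(n)=r^{-pn}\delta_p(n)$. On a model, let
$$A=\omega_{n+1}+\omega_{n+2},\quad B=\omega_0+\omega_1,\quad a=\int A^p\wedge B^q,\quad \eta=\int(A+B)^k-\binom kpa .$$
By \eqref{closedKT} and \eqref{mixed}, $\int A^s\wedge B^{k-s}\le Cr^{-s(n+1)}\delta_s(n+1)$. Hence $\Delta(n+1)\le a\le C\Delta(n+1)$, and by \eqref{gap}, $\eta\le C\sigma^n\min(a,\Delta(n))$.

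Let $P\in\{\omega_{n+1}^p,\omega_{n+2}^p\}$ and $Q\in\{\omega_0^q,\omega_1^q\}$. Put $x_P=\int P\wedge B^q$ and $y_Q=\int A^p\wedge Q$. Both are at most $a$. Inequality \eqref{closedKT} with $M=A+B$ gives $a\int P\wedge Q\le(x_P+\eta)(y_Q+\eta)$. The same inequality for $A^p-P$ gives a matching lower bound, so
$$\int P\wedge Q=x_Py_Q/a+O(\eta).$$
Thus the $2\times2$ matrix $(\int P\wedge Q)$ has determinant $O(a\eta)$. This determinant is $\pm r^{-k}d_k\,(\Delta(n+1)^2-\Delta(n)\Delta(n+2))$. Consecutive terms of the sequence $\Delta(n+1)/\Delta(n)$ therefore differ by $O(\sigma^n)$. Its limit must be $\lambda r^{-p}$, and the result follows.
\end{proof}

\section{Sublevel sets of quasi-psh functions}

From here on, $f$ is as in Theorem \ref{main}. Put
$$T_\ell^+:=\lambda^{-\ell}(f^\ell)^*\omega^p,\qquad T_j^-:=\lambda^{-j}(f^j)_*\omega^q .$$
These forms have bounded mass. For $n=\ell+j$, the measure $T_\ell^+\wedge T_j^-$ is the image of $T_n^+\wedge\omega^q$ under $f^j$.

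An $\omega$-psh function $w$ is \emph{normalized} if $\sup w=0$. Such functions are uniformly bounded in $L^1$. We use freely that $\omega$-psh functions are decreasing limits of smooth ones \cite{BK}.

\begin{proposition}\label{tight}
For every admissible $r$ there is $C$ such that, for all normalized $w$, all $\ell,j\ge0$ and all $m>0$,
$$\int\min(1,-w/m)\,T_\ell^+\wedge T_j^-\le C(r^j/m)^{1/2}.$$
\end{proposition}

The holomorphic case follows from the next lemma, which is in the spirit of \cite{DNV}.

\begin{lemma}\label{holopot}
Let $f$ be holomorphic and $r$ admissible. For every smooth closed positive $(p,p)$-form $\Omega$ and every $\omega$-psh function $w\le0$,
$$\int-w\,\Omega\wedge T_j^-\le C\int-w\,\Omega\wedge\omega^q+C\|\Omega\|r^j,\qquad\int-w\,T_\ell^+\wedge\omega^q\le C\int-w\,\omega^k+C .$$
\end{lemma}

\begin{proof}
We may take $w$ smooth. Let $\alpha_i$ and $\beta_i$ be the harmonic forms in the classes of $T_i^+$ and $T_i^-$. They form bounded families. On cohomology, $f^*f_*=f_*f^*=d_k$. Hence
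$$\lambda^{-1}f^*\alpha_i-\alpha_{i+1}=dd^cV_i,\qquad \beta_i-\lambda d_k^{-1}f^*\beta_{i+1}=dd^cW_i,$$
with uniformly bounded smooth forms $V_i,W_i$. Pushing the second identity forward gives $\lambda^{-1}f_*\beta_i-\beta_{i+1}=\lambda^{-1}dd^cf_*W_i$.

By telescoping, $T_\ell^+=\alpha_\ell+dd^cV$ and $T_j^-=\beta_j+dd^cW$, where, in the strong sense,
$$\pm V\le D:=C\sum_{i<\ell}\lambda^{-i}(f^i)^*\omega^{p-1},\qquad \pm W\le D':=C\sum_{i\le j}\lambda^{-i}(f^i)_*\omega^{q-1}.$$
(If $q=0$, then $W=0$.) By \eqref{gap}, $\|D\|\le C$ and $\|D'\|\le Cr^j$. Now move $dd^c$ onto $w$ and use $\pm dd^cw\le\omega+\omega_w$. The resulting integrals depend only on cohomology classes, and are bounded by $C\|\Omega\|\|D'\|$ and $C\|D\|$ respectively.
\end{proof}

Suppose now that $X\subset\PP^e$ and $f$ are defined over a number field $K\subset\mathbb C$ containing $\sqrt{-1}$. Changing the K\"ahler form only affects the constant in Proposition \ref{tight}, so we take the Fubini--Study form. We may also take $r$ rational.

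Let $\Xi$ be the space of $k$-tuples $\xi=(H_1,\dots,H_k)$ of hyperplanes. Let $h\ge0$ denote the standard heights on $X(\Qb)$ and $\Xi(\Qb)$. Put
$$Z_n(\xi):=\{x\in U_n:\ x\in H_1\cap\dots\cap H_q,\ f^n(x)\in H_{q+1}\cap\dots\cap H_k\}.$$
For general $\xi$, this set has $\delta_p(n)$ points. By Crofton's formula, $(f^n)^*\omega^p\wedge\omega^q=\int[Z_n(\xi)]\,d\xi$, where $d\xi$ is the unitarily invariant probability measure. Three-term height inequalities such as \eqref{h1} below come from \cite{Wa,MW,Xi}.

\begin{lemma}\label{height}
There are $N$ and $C$ with the following property. For $n\ge N$ and $\xi\in\Xi(\Qb)$ outside a proper algebraic subset depending on $n$,
$$h(f^j(x))\le Cr^j(1+h(\xi))\qquad\text{for }x\in Z_n(\xi),\ 0\le j\le n .$$
\end{lemma}

\begin{proof}
We use Siu's criterion \cite[Theorem 2.2.15]{La}. If $D_1,D_2$ are nef $\mathbb Q$-divisors on a projective variety of dimension $l$ and $D_1^l>lD_1^{l-1}D_2$, then $D_1-D_2$ is big. In that case $h_{D_2}\le h_{D_1}+C$ on a dense Zariski open set.

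Let $L_a$ be the pull-back of the hyperplane class by $f^a$, on a model. Let $N$ be large and $a,b\in[N,2N)$.

First take $D_1=L_0+r^{-a-b}L_{a+b}$ and $D_2=3r^{-a}L_a$. We have $D_1^k\ge C^{-1}(\lambda r^{-p})^{a+b}$. By \eqref{mixed}, \eqref{gap} and Proposition \ref{degree},
$$D_1^{k-1}D_2\le C\sum_sr^{-sb}\delta_s(b)\,r^{-(s+1)a}\delta_{s+1}(a)\le C\sigma^N(\lambda r^{-p})^{a+b}.$$
So for general $x$,
\begin{equation}\label{h1}
3r^{-a}h(f^a(x))\le h(x)+r^{-a-b}h(f^{a+b}(x))+C .
\end{equation}

Next consider a model of the variety $\{(x,H_1,\dots,H_q):x\in\bigcap H_i\}$. Take $D_1=r^{-a}L_a+c\mathcal H$ and $D_2=2L_0$, where $\mathcal H$ is the pull-back of an ample class on the space of $q$-tuples of hyperplanes. Compare the leading coefficients in $c$. Siu's condition holds for large $c$ as soon as $\delta_p(a)>2pr^a\delta_{p-1}(a)$, which is true for large $N$.

On the variety $\{(x,H_{q+1},\dots,H_k):f^a(x)\in\bigcap H_i\}$, take instead $D_1=L_0+c\mathcal H$ and $D_2=2r^{-a}L_a$. The condition becomes $\delta_p(a)>2qr^{-a}\delta_{p+1}(a)$, which is also true for large $N$. At general points of these two varieties we get, respectively,
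\begin{equation}\label{h2}
2h(x)\le r^{-a}h(f^a(x))+C(1+h(\xi)),\qquad 2r^{-a}h(f^a(x))\le h(x)+C(1+h(\xi)).
\end{equation}

Choose $0=n_0<\dots<n_l=n$ with steps in $[N,2N)$, and put $u_i=r^{-n_i}h(f^{n_i}(x))$. The variety $\{(x,\xi):x\in Z_n(\xi)\}$ is irreducible of dimension $\dim\Xi$, and it dominates each variety used above. So for general $\xi$, all the inequalities apply along the orbit of every $x\in Z_n(\xi)$. With $B=C(1+h(\xi))$ they give
$$3u_i\le u_{i-1}+u_{i+1}+B\quad(0<i<l),\qquad 2u_0\le u_1+B,\qquad 2u_l\le u_{l-1}+B .$$
Looking at an index where $u_i$ is maximal, we get $\max u_i\le B$. The remaining values of $j$ follow from the bound $h\circ f\le C(1+h)$, valid on a dense Zariski open set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tight}]
If $f$ is holomorphic, Lemma \ref{holopot} gives $\int-w\,T_\ell^+\wedge T_j^-\le Cr^j$, which suffices. Consider the arithmetic case and put $n=\ell+j$. For $n<N$ there are finitely many measures, and normalized functions are uniformly integrable against each of them, as one sees on a model. So let $n\ge N$.

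For a bounded $\omega$-psh function $v\le0$, put
$$I(v):=\frac1{(k+1)\int\omega^k}\sum_{s=0}^k\int v\,\omega_v^s\wedge\omega^{k-s}.$$
Suppose first that $v$ is smooth. Multiply the Fubini--Study metric of $\mathcal O_X(1)$ by $e^{-v}$ at the place $K\subset\mathbb C$. This adds $c_0\bar v(x)$ to the height of a point $x$ and $c_0I(v)$ to the normalized height of $X$. Here $c_0=2/[K:\mathbb Q]$, and $\bar v(x)$ is the average of $v$ over the conjugates of $x$ over $K$. Zhang's inequality \cite[Theorem 1.10]{Zh} says that, for a semipositive adelic metric on an ample line bundle, the essential minimum of the height is at least the normalized height of $X$. Hence, outside a proper algebraic subset,
\begin{equation}\label{zhang}
-\bar v(x)\le C(1+h(x))-I(v).
\end{equation}

There are finite Galois-stable families of points of $\Xi(\Qb)$, of uniformly bounded height, which equidistribute to an absolutely continuous measure $\mu\ge C^{-1}d\xi$. To see this, note that the $x$-coordinates of the torsion points of $y^2=x^3-x$ have bounded height and equidistribute on $\PP^1$ with density proportional to $|x^3-x|^{-1}$. Then take products and apply a finite surjection $(\PP^1)^{ke}\to\Xi$ defined over $\mathbb Q$.

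Average \eqref{zhang} over the points $f^j(x)$, where $x\in Z_n(\xi)$ and $\xi$ runs through such a family. We discard the $\xi$ lying in a proper algebraic subset defined over $K$; this subset is $\mu$-negligible. By Lemma \ref{height} and Crofton's formula, and since $v\le0$, we obtain in the limit
$$\int-v\,T_\ell^+\wedge T_j^-\le C(r^j-I(v)).$$
By decreasing approximation and the monotonicity of $I$, this extends to bounded $v$.

Take $v=\eps\max(w,-m)$ with $0<\eps\le1$. Each measure $\omega_v^s\wedge\omega^{k-s}$ is at most $\omega^k$ plus a positive measure of mass $O(\eps)$. Thus $-I(v)\le C(1+\eps^2m)$, and
$$\eps m\int\min(1,-w/m)\,T_\ell^+\wedge T_j^-\le C(r^j+\eps^2m).$$
If $m\ge r^j$, choose $\eps=(r^j/m)^{1/2}$. Otherwise the assertion is trivial.
\end{proof}

We now fix $r$ and $\sigma$ for the rest of the paper. Let $\cF(t)$ be the set of smooth closed positive forms $\Omega=\omega^p+dd^cU$, where $U$ is smooth and $-D\le U\le0$ for some smooth closed positive $(p-1,p-1)$-form $D$ of mass at most $t$.

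\begin{corollary}\label{tight2}
For $\Omega\in\cF(t)$, normalized $w$ and $m>0$,
$$\lambda^{-\ell}\int\min(1,-w/m)\,(f^\ell)^*\Omega\wedge T_j^-\le C\Big(\frac{(r\sigma)^j}m\Big)^{1/2}+C\,\frac tm\Big(\frac\sigma r\Big)^\ell .$$
\end{corollary}

\begin{proof}
Apply Proposition \ref{tight}, with $r\sigma$ in place of $r$, to the term $\omega^p$. For the term $dd^cU$, integrate by parts on a model. With $v=\max(w,-m)$, we have $dd^c(-v/m)=(\omega-\omega_v)/m$. So this term is at most
$$m^{-1}\lambda^{-\ell}\int\omega_v\wedge(f^\ell)^*D\wedge T_j^-=m^{-1}\lambda^{-\ell}\int\omega\wedge(f^\ell)^*D\wedge T_j^-\le Ctm^{-1}\lambda^{-\ell}\delta_{p-1}(\ell),$$
by \eqref{mixed}. Conclude with \eqref{gap}.
\end{proof}

\section{Equidistribution for smooth forms}

Let $\cB$ be the set of smooth $(q,q)$-forms $\beta$ such that $\beta$, $\omega^q-\beta$ and $\omega^{q+1}\pm dd^c\beta$ are strongly positive. This set spans the real test forms and is stable under $\beta\mapsto\omega^q-\beta$. Here is the key estimate.

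\begin{proposition}\label{rankone}
For every $\eps>0$ there are $N$ and $C_\eps$ with the following property. Let $\ell\ge N$, $j\ge0$, $t\ge1$, $\Omega\in\cF(tr^{\ell+j})$ and $\beta\in\cB$. Let $P$ and $D$ be forms that are smooth on a model, with $D$ closed and positive, such that
$$0\le P\le\lambda^{-\ell}(f^\ell)^*\Omega,\qquad\pm dd^cP\le D .$$
Then
$$\Big|\kappa\lambda^{-j}\int P\wedge(f^j)_*\beta-\|P\|\,\langle T^+_{j+N},\beta\rangle\Big|\le\eps+C_\eps\,t\,(r^j\|D\|+\sigma^j).$$
\end{proposition}

\begin{proof}
The left side is bounded, so we may assume that $\rho:=t(r^j\|D\|+\sigma^j)\le1$. Fix a large $N$ and a model $\pi:Y\to X$ on which $f^N$ is holomorphic. We apply Lemma \ref{KT} on $Y$ with
$$M=\omega+r^{-N}(f^N)^*\omega,\quad Q=\lambda^{-j}(f^j)_*\beta,\quad D_P=D,\quad D_Q=\lambda^{-j}(f^j)_*\omega^{q+1},$$
and with any K\"ahler form $\omega_Y\ge M$. Below, only the constants written $C_N$ depend on $N$.

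Put $\Lambda=(\lambda r^{-p})^N$. Expand the powers of $M$ and use \eqref{mixed}, \eqref{gap} and Proposition \ref{degree}. Since $\Omega$ is cohomologous to $\omega^p$, we find
\begin{align*}
\int M^k&\ge\binom kp\Lambda\,(\kappa-C\sigma^N),\\
\int P\wedge M^q&\le\|P\|+C\sum_{s\ge1}\lambda^{-\ell}r^{-sN}\delta_p(\ell-N)\delta_{p+s}(N)\le\|P\|+C\sigma^N,\\
\int Q\wedge M^p&\le\Lambda\langle T^+_{j+N},\beta\rangle+C\sum_{s<p}r^{-sN}\delta_s(N)\le\Lambda\big(\langle T^+_{j+N},\beta\rangle+C\sigma^N\big).
\end{align*}
Also $\int D_P\wedge M^{q-1}\le C_N\|D\|$ and $\int D_Q\wedge M^{p-1}\le C_N(\sigma/r)^j$.

It remains to bound $\nu[\cdot]$ for $\nu=P\wedge Q$. Let $u$ be $\omega_Y$-psh with $\max u=0$, and let $g\le0$ be a quasi-potential of $\pi_*\omega_Y$. Then $u\circ\pi^{-1}+g$ extends to a $C_N\omega$-psh function on $X$ whose integral is at least $-C_N$. So there is a normalized $w$ such that, outside an analytic set, $\{u\le-C_Nm\}\subset\{w\le-m\}$ for all $m\ge1$. For $L\ge1$, Corollary \ref{tight2} with $m=Ltr^j$ now gives
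$$\nu[C_NLtr^j]\le CL^{-1/2}.$$

Lemma \ref{KT} at this level yields
$$\kappa\int P\wedge Q-\|P\|\,\langle T^+_{j+N},\beta\rangle\le C\sigma^N+CL^{-1/2}+C_{N,L}\,\rho .$$
The same bound holds when $P$ is replaced by $\lambda^{-\ell}(f^\ell)^*\Omega-P$, when $\beta$ is replaced by $\omega^q-\beta$, or both. The four left sides add up to
$$\kappa\|T^+_{\ell+j}\|-\|T_\ell^+\|\,\|T^+_{j+N}\|=O(\sigma^N).$$
Each of them therefore satisfies a lower bound of the same size. Take $N$ and $L$ large.
\end{proof}

\begin{corollary}\label{smooth}
The forms $T_n^+$ converge to a current $T^+$ of mass $\kappa$ which gives no mass to pluripolar sets. For every closed real $(p,p)$-form $\alpha$ with continuous coefficients, $\alpha_n:=\lambda^{-n}(f^n)^*\alpha$ converges to a multiple of $T^+$.
\end{corollary}

\begin{proof}
Let $\alpha$ be smooth and closed with $0\le\alpha\le\omega^p$. Proposition \ref{rankone} with $\Omega=\omega^p$, $P=\alpha_\ell$, $D=0$ and $t=1$ gives
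$$\big|\kappa\langle\alpha_{\ell+j},\beta\rangle-\|\alpha_\ell\|\,\langle T^+_{j+N},\beta\rangle\big|\le\eps+C_\eps\sigma^j\qquad\text{for all }\ell\ge N .$$
Take $\alpha=\omega^p$, fix $j$ large and let $\ell\to\infty$. This shows that $\langle T_n^+,\beta\rangle$ is a Cauchy sequence, so $T^+$ exists.

For general $\alpha$, let first $j\to\infty$, and then $\ell\to\infty$ along a sequence on which $\|\alpha_\ell\|$ converges. It follows that $\alpha_n$ converges to a multiple of $T^+$. By linearity this holds for all smooth closed forms. A continuous closed form is a uniform limit of smooth closed ones, for instance by the heat flow. An error bounded by $\eps\omega^p$ is pulled back to an error bounded by $\eps T_n^+$, so the continuous case follows.

Finally, Proposition \ref{tight} with $j=0$ and lower semicontinuity give $\int\min(1,-w/m)\,T^+\wedge\omega^q\le Cm^{-1/2}$. Every pluripolar set lies in $\{w=-\infty\}$ for some normalized $w$ \cite{GZ}, so it has no mass.
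\end{proof}

\section{Regularization and cut-off functions}

We use a variant of the regularization of Dinh and Sibony \cite{DS1}. Recall from their paper that every closed positive current is a limit of differences of smooth closed positive forms of bounded mass.

Patching the local functions $\|z-z'\|^2$, we get a smooth function $\rho\le1/2$ on $X\times X$ which is comparable to the squared distance. Put
$$\phi=\tfrac12\log\rho,\qquad\phi_t=\tfrac12\log(\rho+e^{-2t})\quad(t\ge1).$$
Let $\pi_1,\pi_2$ be the two projections, and let $\theta$ be a large multiple of $\pi_1^*\omega+\pi_2^*\omega$. Off the diagonal, $\Theta=\theta+dd^c\phi$ is the restriction of a K\"ahler form on the blow-up of the diagonal. The forms $\Theta_t=\theta+dd^c\phi_t$ are smooth and positive, with coefficients $O(1/\rho)$, and $-t\le\phi_t\le0$.

For a closed positive $(p,p)$-current $S\neq0$, define
$$S_t:=(\pi_2)_*(\pi_1^*S\wedge\Theta_t^k),\qquad S^\flat:=(\pi_2)_*(\pi_1^*S\wedge\Theta^k),$$
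where $\Theta^k$ is the pointwise power. This kernel is $O(\rho^{1-k})$. Hence $S^\flat$ is a closed positive form with $L^1$ coefficients, and finitely many iterations of $\flat$ produce a continuous form \cite[Lemma 2.1]{DS1}.

The form $(\pi_2)_*(\pi_1^*S\wedge\theta^k)$ is a positive multiple of $\omega^p$. We rescale $S$ so that it equals $\omega^p$.

\begin{lemma}\label{reg}
We have $S_t\in\cF(Ct)$. Moreover, $|\langle S+S^\flat-S_t,\Psi\rangle|\le Ce^{-t}\|\Psi\|_{C^2}$ for every test form $\Psi$.
\end{lemma}

\begin{proof}
The first assertion follows from $\Theta_t^k-\theta^k=dd^c(\phi_t\sum_i\Theta_t^i\wedge\theta^{k-1-i})$. For the second, write $\dot\phi_t=-e^{-2t}/(\rho+e^{-2t})$. Then
\begin{equation}\label{deriv}
\frac d{dt}\langle S_t,\Psi\rangle=k\int\dot\phi_t\,\pi_1^*S\wedge\Theta_t^{k-1}\wedge\pi_2^*dd^c\Psi .
\end{equation}
Integrating first in the second variable, we see that this is $O(te^{-2t}\|S\|\|\Psi\|_{C^2})$. So $S_t$ converges at the stated rate, uniformly for $S$ of bounded mass.

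By King's formula \cite[Chapter III]{De}, $\Theta_t^k$ converges to $\Theta^k$ plus the current of integration on the diagonal. Thus the limit is $S+S^\flat$ when $S$ is smooth. The general case follows by approximation, since the convergence is uniform in $S$.
\end{proof}

The following reduction will be used twice. Write $S^{(0)}=S$ and $S^{(i+1)}=(S^{(i)})^\flat$. Then $S$ is an alternating sum of currents $S^{(i)}+S^{(i+1)}$ and of one continuous form, and Corollary \ref{smooth} applies to the latter. So \emph{to prove equidistribution for a class of currents stable under $\flat$, it suffices to prove it for $S+S^\flat$, for all $S$ in the class.}

We turn to cut-off functions; compare \cite[Section 6]{AV}. For a proper analytic set $Z$, there is a normalized function $\psi=c\log\rho_Z$, where $\rho_Z$ is smooth and locally comparable to the sum of the squared moduli of generators of the ideal of $Z$ \cite[Lemma 2.1]{DP}. We call it a \emph{weight} for $Z$, and take $\psi=0$ if $Z$ is empty. On $\{\psi\ge-m\}$ with $m\ge1$, the distance to $Z$ is at least $e^{-Cm}$, and the first two derivatives of $\psi$ are at most $e^{Cm}$.

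Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-1/2,\infty)$. Consider, on a model, a finite sum $\Phi=\sum_i m_i^{-1}\psi\circ f^i$ with $m_i>0$, and put $\gamma_0=\sum_im_i^{-1}(f^i)^*\omega$. Then $\chi(\Phi)$ is smooth, and
\begin{equation}\label{cut}
1-\chi(\Phi)\le2\sum_i\min(1,-\psi\circ f^i/m_i),\qquad\pm dd^c\chi(\Phi)\le C\gamma .
\end{equation}
Here $C$ is absolute, and $\gamma$ is a smooth closed positive form cohomologous to $2\gamma_0$. Indeed, let $\tau$ be a smooth convex increasing function, constant near $-\infty$, with $\tau'\le1$ and with $\tau',\tau''>0$ on $[-1,0]$. Then we can take
$$\gamma=2\gamma_0+dd^c\tau(\Phi)=(2-\tau')\gamma_0+\tau'\,(\gamma_0+dd^c\Phi)+\tau''\,d\Phi\wedge d^c\Phi .$$

\section{Equidistribution for arbitrary currents}

\begin{proof}[Proof of Theorem \ref{main}]
The assertions on $T^+$ are in Corollary \ref{smooth}. By the reduction of Section 5, it suffices to treat $R=S+S^\flat$. Put $R_n=\lambda^{-n}(f^n)^\bullet R$. On $U_n$, the forms $(f^n)^*S_t$ converge to $(f^n)^*R$, so $\|R_n\|\le\|T_n^+\|$. In particular, all the pull-backs in the theorem have finite mass, and they are closed by the Skoda--El Mir theorem.

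Put $c=\kappa^{-1}\limsup\|R_n\|$. It is enough to prove that
\begin{equation}\label{fatou}
\liminf_{n\to\infty}\langle R_n,\beta\rangle\ge c\,\langle T^+,\beta\rangle\qquad\text{for all }\beta\in\cB .
\end{equation}
Indeed, \eqref{fatou} for $\omega^q-\beta$ then gives $\limsup\langle R_n,\beta\rangle\le c\langle T^+,\beta\rangle$. The formula for the constant follows by comparing masses.

Fix $\eps>0$, and let $N$ be as in Proposition \ref{rankone}. Fix $\ell\ge N$ and put $\ell'=\lfloor\ell/2\rfloor$. Let $\psi$ be a weight for $\Sigma$. For $n>\ell$, put $j=n-\ell$ and $m_i=nr^i$, and define
$$\chi_1=\chi\Big(\sum_{0\le i<j+\ell'}\frac{\psi\circ f^i}{m_i}\Big),\qquad\chi_2=\chi\Big(\sum_{\ell'\le i<\ell}\frac{\psi\circ f^i}{m_{j+i}}\Big),\qquad\varphi=\chi_1\cdot(\chi_2\circ f^j)\,\beta .$$
Below, $o(1)$ refers to $n\to\infty$, and the constants do not depend on $\ell$ or $n$.

\smallskip\noindent\emph{Step 1: replacing $R$ by a smooth form.}
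The support of $\varphi$ is a compact subset of $U_n$, on which $\psi\circ f^i\ge-m_i$ for all $i<n$. Apply the \L ojasiewicz inequality to the Jacobians of the two projections of a resolution of the graph of $f$. It shows that, on $\{\psi\ge-m\}$ with $m\ge1$, the derivatives of order at most $3$ of $f$ and of its local inverses are bounded by $e^{Cm}$.

By the chain rule, $(f^n)_*\varphi$ is a smooth form on $X$ with
$$\|(f^n)_*\varphi\|_{C^2}\le\exp\Big(C\sum_{i<n}m_i\Big)\le\exp(C_1nr^n).$$
Let $\Omega=S_t$ with $t=2C_1nr^n$. Lemma \ref{reg} gives $\Omega\in\cF(Cnr^n)$ and
$$\langle R_n,\beta\rangle\ge\langle R_n,\varphi\rangle=\lambda^{-n}\int(f^n)^*\Omega\wedge\varphi+o(1).$$

\smallskip\noindent\emph{Step 2: removing $\chi_1$.}
By \eqref{cut} and Corollary \ref{tight2}, applied at each time $i$ with $m=m_i$,
$$\lambda^{-n}\int(1-\chi_1)(f^n)^*\Omega\wedge\omega^q\le C\sum_{i<j+\ell'}\big((\sigma^i/n)^{1/2}+\sigma^{n-i}\big)\le o(1)+C\sigma^{\ell'}.$$
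So, with $P=\chi_2\,\lambda^{-\ell}(f^\ell)^*\Omega$, we have
$$\langle R_n,\beta\rangle\ge\lambda^{-j}\int P\wedge(f^j)_*\beta-C\sigma^{\ell'}-o(1).$$

\smallskip\noindent\emph{Step 3: $P$ is almost closed.}
By \eqref{cut}, $\pm dd^cP\le D:=C\gamma\wedge\lambda^{-\ell}(f^\ell)^*\Omega$. By \eqref{mixed} and \eqref{gap},
$$\|D\|\le C\sum_{\ell'\le i<\ell}\frac{\lambda^{-\ell}\delta_p(\ell-i)\,\delta_{p+1}(i)}{nr^{j+i}}\le\frac{C\sigma^{\ell'}}{nr^j}.$$
(If $p=k$, take $D=0$.) Proposition \ref{rankone}, with the parameter $t$ there equal to $Cn$, now gives
$$\kappa\lambda^{-j}\int P\wedge(f^j)_*\beta\ge\|P\|\,\langle T^+,\beta\rangle-\eps-C'_\eps\sigma^{\ell'}-o(1).$$

\smallskip\noindent\emph{Step 4: conclusion.}
On any given compact subset of $U_\ell$, we have $\chi_2=1$ for large $n$. Also $\Omega\to R$ as $n\to\infty$. Hence $\liminf_n\|P\|\ge\|R_\ell\|$. Combining the steps,
$$\kappa\liminf_{n\to\infty}\langle R_n,\beta\rangle\ge\|R_\ell\|\,\langle T^+,\beta\rangle-\eps-C''_\eps\sigma^{\lfloor\ell/2\rfloor}.$$
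Let $\ell\to\infty$ along a sequence on which $\|R_\ell\|\to c\kappa$, and then let $\eps\to0$. This proves \eqref{fatou}.
\end{proof}

\section{Equidistribution for full pull-backs}

In this section $f$ is holomorphic, and hence finite \cite[Lemma 4.7]{DNV}. By \cite{DS2}, $f^*$ acts continuously on closed positive currents and is compatible with cohomology. For every bounded Borel function $g$,
\begin{equation}\label{pp}
f_*(g\,f^*S)=(f_*g)\,S,
\end{equation}
where $f_*g$ is the sum of $g$ over the fibres, with multiplicity. For continuous $g$ this follows from the smooth case by regularization, and the Borel case follows from the continuous one.

By Corollary \ref{smooth}, the limit $c(S)$ of Theorem \ref{holo} exists and is a linear function of the class of $S$. It is non-negative on positive currents. It satisfies $c(f^*S)=\lambda c(S)$, and hence $c(f_*S)=d_k\lambda^{-1}c(S)$.

We scale the distance so that $X$ has diameter at most $1$, and put $\dist(\cdot,\emptyset)=1$. The next lemma follows the ideas of Favre \cite{Fa}, Dinh \cite{Di} and Dinh--Sibony \cite{DS4}.

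\begin{lemma}\label{loj}
For every $b>1$ there are a proper analytic set $E$ with $f(E)\subset E$, an integer $N$ and a constant $C$ with the following property. Let $n$ be a multiple of $N$, let $m\ge n$, and let $x'$ satisfy $\dist(f^n(x'),E)\ge e^{-m}$. Then every $y\in X$ has a preimage $x\in f^{-n}(y)$ with
$$\log\dist(x,x')\le b^{-n}\log\dist(y,f^n(x'))+Cm .$$
\end{lemma}

\begin{proof}
Let $e_n(x)$ be the local degree of $f^n$ at $x$. It is multiplicative along orbits. The proper analytic set $Z=\bigcap_{n\ge1}\{e_n\ge b^n\}$ is a finite intersection. So there are $n_0$ and $b_1<b$ such that each $x\notin Z$ satisfies $e_n(x)\le b_1^n$ for some $1\le n\le n_0$. Cutting orbits into such pieces, we get $e_n(x)\le Cb_1^n$ whenever $x,\dots,f^{n-1}(x)\notin Z$.

It follows that every point of $Z$ returns to $Z$ within a bounded time. Hence $E=\bigcup_{i\ge0}f^i(Z)$ is a finite union, and $f(E)\subset E$. For large $N$, the map $g=f^N$ has local degree at most $\nu:=\lfloor b^N\rfloor$ outside $g^{-1}(E)$.

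We have the following \L ojasiewicz inequality; compare \cite[Section 2]{DS4}:
\begin{equation}\label{loj1}
\dist(x',g^{-1}(y))^\nu\le C\dist(g(x'),E)^{-C}\dist(y,g(x')).
\end{equation}
To check it, we may assume that $\dist(y,g(x'))$ is small and less than half of $\dist(g(x'),E)$. Locally, $g$ is a ramified covering between open subsets of $\mathbb C^k$. For a linear form $l$, the product of $l(x'-x)$ over $x\in g^{-1}(y)$ is holomorphic in $y$ and vanishes at $y=g(x')$. A suitable choice of $l$ gives $\prod_x\|x'-x\|\le C\|y-g(x')\|$. By the classical \L ojasiewicz inequality, any $\nu+1$ points of $g^{-1}(y)$, counted with multiplicity, form a set of diameter at least $C^{-1}\dist(y,E)^C$. This bounds all but $\nu$ of the factors from below, and \eqref{loj1} follows.

Since $f$ is Lipschitz and $f(E)\subset E$, all the points $f^i(x')$ with $i\le n$ are at distance at least $e^{-Cm}$ from $E$. Apply \eqref{loj1} $n/N$ times along this orbit. At each step, the logarithm of the distance is increased by at most $Cm$ and then divided by $b^N$. Summing the geometric series gives the lemma.
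\end{proof}

We apply the lemma with $b=\sigma^{-1/4}$.

\begin{proposition}\label{offE}
If $S$ has no mass on $E$, then $\lambda^{-n}(f^n)^*S\to c(S)T^+$.
\end{proposition}

\begin{proof}
By the reduction of Section 5, it suffices to treat $R=S+S^\flat$. This current has no mass on $E$ and is cohomologous to $\omega^p$. Since $f^*$ is continuous and $f^*T^+=\lambda T^+$, we may restrict to multiples $n$ of $N$.

Let $\psi$ be a weight for $E$ and let $\beta\in\cB$. Put
$$m=(r\sqrt\sigma)^n,\qquad t_0=r^n,\qquad\varphi=\chi(\psi\circ f^n/m)\,\beta .$$
Then $\|\varphi\|_{C^2}\le e^{Cm}$, and $m=o(b^{-n}t_0)$. We claim that
\begin{equation}\label{claim}
\langle(f^n)^*(R-S_{t_0}),\varphi\rangle\to0 .
\end{equation}

For $t\ge t_0$, consider the positive measure
$$\mu=S(y)\wedge\Theta_t(y,f^n(x'))^{k-1}\wedge\omega^{q+1}(x')$$
on $X\times X$. Its mass is at most $C^n$. Let $W$ be the set of $(y,x')$ with $x'\in\operatorname{supp}\varphi$ and $\phi(y,f^n(x'))<-t/2$. We have $|\dot\phi_t|\le1$ everywhere, and $|\dot\phi_t|\le e^{-t}$ where $\phi\ge-t/2$. As in \eqref{deriv},
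\begin{equation}\label{deriv2}
\Big|\frac d{dt}\langle(f^n)^*S_t,\varphi\rangle\Big|\le e^{Cm}\big(C^ne^{-t}+\mu(W)\big).
\end{equation}

Put $s=b^{-n}t/4$. For large $n$, Lemma \ref{loj} shows that $W$ lies in the image of $\{\phi<-s\}$ under $f^n\times\mathrm{id}$. Let $F=f^n\times f^n$ and $\Gamma=\pi_1^*(f^n)^*S\wedge\pi_2^*\omega^{q+1}$. Formula \eqref{pp} for the map $f^n\times\mathrm{id}$ gives
$$\mu(W)\le\int_{\{\phi<-s\}}F^*\Theta_t^{k-1}\wedge\Gamma .$$

Let $u=\phi_t\circ F-t$ and $v=20b^n\phi_s$. Since $-2t\le u\le-t$, we have
$$\{\phi<-s\}\subset\{v<u\}\qquad\text{and}\qquad\{v\le u\}\subset\{\phi\le-s/5\}.$$
Choose $\theta'=C^n\theta$ so large that $F^*\theta\le\theta'$ and that $v$ is $\theta'$-psh. The comparison principle, obtained by applying Stokes' formula to $\max(u,v)$, gives
$$\mu(W)\le\int_{\{v<u\}}(\theta'_u)^{k-1}\wedge\Gamma\le\int_{\{v\le u\}}(\theta'_v)^{k-1}\wedge\Gamma\le C^ne^{-2s/5}.$$
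For the last inequality, note that $\theta'_v$ has coefficients $O(C^n/\rho)$, and integrate first in $x'$. Integrating \eqref{deriv2} over $t\ge t_0$ now bounds the expression in \eqref{claim} by $e^{Cm}C^n\exp(-b^{-n}t_0/10)$. This tends to $0$, which proves the claim.

Next, $S_{t_0}\in\cF(Cr^n)$. Integration by parts and \eqref{gap} give
$$\lambda^{-n}\langle(f^n)^*S_{t_0},\beta\rangle=\langle T_n^+,\beta\rangle+O(\sigma^n).$$
By \eqref{cut} and Lemma \ref{holopot}, applied with $w=\max(\psi,-m)$ and the admissible number $r\sigma$,
$$0\le\lambda^{-n}\langle(f^n)^*S_{t_0},\beta-\varphi\rangle\le C\int\min(1,-\psi/m)\,S_{t_0}\wedge\omega^q+C(r\sigma)^n/m .$$
The last term is $C\sigma^{n/2}$. The integral tends to $0$, because $S_{t_0}\to R$, the continuous functions $\min(1,-\psi/m)$ decrease to $\one_E$, and $R$ has no mass on $E$.

Together with \eqref{claim}, this gives $\liminf\lambda^{-n}\langle(f^n)^*R,\beta\rangle\ge\langle T^+,\beta\rangle$. The masses converge to $\kappa$, so replacing $\beta$ by $\omega^q-\beta$ finishes the proof.
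\end{proof}

\begin{proof}[Proof of Theorem \ref{holo}]
The sets $E_n=\{y:f^{-n}(y)\subset E\}$ are analytic, since $f^n$ is a ramified covering. They decrease, since $f(E)\subset E$. So they are equal to a fixed set $\cE$ for $n\ge n_1$, where $n_1\ge1$. Clearly $f^{-1}(\cE)\subset\cE$. The decreasing sequence $f^{-n}(\cE)$ is stationary and $f$ is surjective, so $f^{-1}(\cE)=\cE$.

Suppose first that $S$ has no mass on $\cE$, and put $\widetilde S_n=\lambda^{-n}(f^n)^*S$. By \eqref{pp}, these currents have no mass on $\cE$ either. The function $(f^{n_1})_*\one_E$ vanishes outside $E$ and is at most $d_k^{n_1}-1$ on $E\setminus\cE$. Hence \eqref{pp} gives
$$(f^{n_1})_*(\one_E\widetilde S_{n+n_1})\le\lambda^{-n_1}(d_k^{n_1}-1)\,\one_E\widetilde S_n .$$
Both sides are closed, by the Skoda--El Mir theorem. Applying $c$, we obtain
$$c(\one_E\widetilde S_{n+n_1})\le(1-d_k^{-n_1})\,c(\one_E\widetilde S_n).$$
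So $c(\one_E\widetilde S_n)\to0$.

Apply Proposition \ref{offE} to $\one_{X\setminus E}\widetilde S_n$. It shows that every limit value of the sequence $(\widetilde S_i)$ dominates $(c(S)-c(\one_E\widetilde S_n))\,T^+$, for each $n$. Such a limit value therefore dominates $c(S)T^+$. It has the same mass as $c(S)T^+$, so the two are equal.

For general $S$, write $S=\one_{X\setminus\cE}S+\one_\cE S$. The normalized pull-backs of the first term converge to a multiple of $T^+$, which has no mass on $\cE$. Those of the second term are supported in $\cE$, and their masses tend to $\kappa\,c(\one_\cE S)$. Hence the sum converges to $c(S)T^+$ exactly when $c(\one_\cE S)=0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ah} T. Ahn, Inverse images of positive closed currents under holomorphic endomorphisms of compact K\"ahler manifolds, arXiv:2405.00607.
\bibitem{AV} T. Ahn, D.-V. Vu, Equidistribution for non-pluripolar currents on compact K\"ahler manifolds, arXiv:2309.12099.
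\bibitem{BK} Z. B\l ocki, S. Ko\l odziej, On regularization of plurisubharmonic functions on manifolds, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, Degree growth of meromorphic surface maps, Duke Math. J. 141 (2008).
\bibitem{Bu} X. Buff, Courants dynamiques pluripolaires, arXiv:1003.2219.
\bibitem{DF} N.-B. Dang, C. Favre, Spectral interpretations of dynamical degrees and applications, Ann. of Math. 194 (2021).
\bibitem{De} J.-P. Demailly, Complex analytic and differential geometry, online book.
\bibitem{DP} J.-P. Demailly, M. P\u aun, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, Ann. of Math. 159 (2004).
\bibitem{Di} T.-C. Dinh, Analytic multiplicative cocycles and holomorphic dynamical systems, Complex Var. Elliptic Equ. 54 (2009).
\bibitem{DNT} T.-C. Dinh, V.-A. Nguyen, T. T. Truong, Equidistribution for meromorphic maps with dominant topological degree, arXiv:1303.5992.
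\bibitem{DNV} T.-C. Dinh, V.-A. Nguyen, D.-V. Vu, Super-potentials, densities of currents and number of periodic points for holomorphic maps, Adv. Math. 331 (2018).
\bibitem{DS1} T.-C. Dinh, N. Sibony, Regularization of currents and entropy, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem{DS2} T.-C. Dinh, N. Sibony, Pull-back of currents by holomorphic maps, Manuscripta Math. 123 (2007).
\bibitem{DS3} T.-C. Dinh, N. Sibony, Super-potentials for currents on compact K\"ahler manifolds and dynamics of automorphisms, J. Algebraic Geom. 19 (2010).
\bibitem{DS4} T.-C. Dinh, N. Sibony, Equidistribution speed for endomorphisms of projective spaces, Math. Ann. 347 (2010).
\bibitem{Fa} C. Favre, Multiplicity of holomorphic functions, Math. Ann. 316 (2000).
\bibitem{GV} T. Gauthier, G. Vigny, Complex dynamics of birational maps of $\PP^k$ defined over a number field, arXiv:2303.12585.
\bibitem{GZ} V. Guedj, A. Zeriahi, Intrinsic capacities on compact K\"ahler manifolds, J. Geom. Anal. 15 (2005).
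\bibitem{Hu} F. Hu, Degree growth of rational and meromorphic self-maps, arXiv:2610.18094.
\bibitem{JR} M. Jonsson, P. Reschke, On the complex dynamics of birational surface maps defined over number fields, arXiv:1505.03559.
\bibitem{La} R. Lazarsfeld, Positivity in algebraic geometry I, Springer, 2004.
\bibitem{LX} B. Lehmann, J. Xiao, Correspondences between convex geometry and complex geometry, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).
\bibitem{LYY} Q. Liu, Y. Yang, Z. You, Exponential equidistribution of inverse images of algebraic cycles in projective space, arXiv:2612.26471.
\bibitem{LV} M. Luo, M. Vergamini, Green currents of holomorphic correspondences on compact K\"ahler manifolds, arXiv:2603.06093.
\bibitem{MW} Y. Matsuzawa, L. Wang, Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps, arXiv:2212.05804.
\bibitem{Po} D. Popovici, Sufficient bigness criterion for differences of two nef classes, Math. Ann. 364 (2016).
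\bibitem{Wa} L. Wang, Periodic points and arithmetic degrees of certain rational self-maps, arXiv:2201.12750.
\bibitem{Xi} J. Xie, Algebraic dynamics and recursive inequalities, arXiv:2402.12678.
\bibitem{Ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).
\bibitem{Zh} S.-W. Zhang, Small points and adelic metrics, J. Algebraic Geom. 4 (1995).
\end{thebibliography}

\end{document}
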